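\documentclass[a4paper]{amsart}

\usepackage[english]{babel}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newcommand{\restatename}{}
\newtheorem*{restated}{\restatename}
\newenvironment{restate}[2]
  {\renewcommand{\restatename}{#1~\ref{#2}}\begin{restated}}
  {\end{restated}}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\pol}{\mathcal{P}}
\newcommand{\ddbar}{i\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\from}{\colon}
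\DeclareMathOperator{\EMod}{Mod^{\pm}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\rank}{rank}

\title[Mapping class groups and CAT(0) polyhedral complexes]
{Fixed points of mapping class groups in CAT(0) polyhedral complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the mapping class group of a surface of genus $g \geq 3$ has a fixed point whenever it acts cellularly on a CAT(0) polyhedral complex of dimension less than $6g-6$.
Bridson proved this in dimensions less than $g$ and raised the question of whether $6g-6$ is the true threshold.
Our bound extends to a class of stratified CAT(0) spaces that contains the Weil--Petersson completion of Teichm\"uller space, and in that class it is sharp.
In piecewise hyperbolic complexes there is a fixed point in every dimension.

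An action with no fixed point gives rise to a harmonic map from Teichm\"uller space.
We show that this map is pluriharmonic, and use the intersection theory of the Deligne--Mumford compactification to bound its rank from below.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the non-positively curved complexes on which the mapping class group $\EMod(S)$ of a surface $S$ can act.
Bell, Disarlo and Tang \cite{BDT} introduced a cubical model for this group, the polygonalisation complex $\pol(S)$, and located the vertices at which it violates Gromov's link condition.
By a theorem of Kapovich and Leeb \cite{KL}, in genus at least three no geometric model is CAT(0).
However, that obstruction only applies to proper actions.
It leaves open the possibility of repairing $\pol(S)$, or any other model, by coning, collapsing and reshaping cells, at the price of infinite stabilisers.
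We show that no repair of dimension less than $6g-6$ exists.

\begin{restate}{Theorem}{thrm:main}
Let $S$ have genus $g \geq 3$.
Every cellular action of $\EMod(S)$ on a CAT(0) polyhedral complex of dimension less than $6g-6$ has a fixed point.
\end{restate}

Here polyhedral complexes have finitely many shapes of cells.
They need not be locally finite, and the action need not be proper, cocompact or faithful.
In the language of Farb \cite{Farb}, the mapping class group has property $\mathrm{FA}_{6g-7}$.

The case of trees is due to Culler and Vogtmann \cite{CV}.
For closed $S$, Bridson \cite[Theorem~A]{Bri12} used Helly's theorem to find a fixed point for every semisimple action on a complete CAT(0) space of dimension less than $g$.
The Weil--Petersson completion of Teichm\"uller space has dimension $6g-6$, and in the same paper Bridson raised the question of whether any smaller space admits a semisimple action with no fixed point.
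Theorem~\ref{thrm:main} answers this for polyhedral complexes.

The proof also applies to \emph{stratified spaces}: CAT(0) spaces assembled from manifolds of non-positive complex sectional curvature (Definition~\ref{def:stratified}).
These include polyhedral complexes, symmetric spaces of non-compact type and the Weil--Petersson completion.
In this generality we ask the action to be \emph{tame} (Definition~\ref{def:tame}), and we can then determine the least dimension exactly.
Write $G_{g,n}$ for the pure mapping class group of the closed surface of genus $g \geq 3$ with $n$ marked points.

\begin{restate}{Theorem}{thrm:sharp}
Suppose that $G_{g,n}$ acts tamely, with no fixed point, on a stratified space $X$.
If $k$ of the $n$ point-pushing subgroups have no fixed point then
\[ \dim X \geq 6g-6+2k. \]
For every $0 \leq k \leq n$ there is such an action for which equality holds.
\end{restate}

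When the cells are hyperbolic no bound on the dimension is needed.

\begin{restate}{Theorem}{thrm:hyperbolic}
Let $S$ have genus $g \geq 3$.
Every cellular action of $\EMod(S)$ on a piecewise hyperbolic CAT(0) complex has a fixed point.
\end{restate}

We replace Helly's theorem with harmonic maps, in the tradition of Gromov--Schoen \cite{GS} and Korevaar--Schoen \cite{KS93} \cite{KS97}.
There are three steps.

First, we show that an equivariant harmonic map $u$ of finite energy from Teichm\"uller space to $X$ is pluriharmonic (Theorem~\ref{thrm:pluri}).
For smooth targets this is the theorem of Siu and Sampson \cite{Siu} \cite{Sampson}.
It has been extended to Euclidean buildings \cite{GS}, to DM-complexes \cite{DM16} and to the Weil--Petersson completion \cite{DM21}, in each case by estimating the size of the singular set.
We avoid such estimates by showing that the linearised curvature of the pulled back metric is a measure and applying a theorem of De Philippis and Rindler \cite{DPR}.

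Second, the $(2,0)$--part of the pulled back metric is a holomorphic symmetric differential, as it is for maps to buildings \cite{BDDM}.
We show that moduli space has no differentials of this kind (Proposition~\ref{prop:no_differentials}).
The argument adapts Pandharipande's idea of testing effective divisors against powers of a $\psi$--class \cite{Pan}.

Third, the $(1,1)$--part defines a nef class on the Deligne--Mumford compactification.
By work of Gibney, Keel and Morrison \cite{GKM}, such a class has non-zero powers up to degree at least $3g-3$.
This forces $u$ to have rank at least $6g-6$ somewhere.

We do not settle Bridson's question for arbitrary complete CAT(0) spaces, since the first step needs a sign on the complex sectional curvature.
Nor do we know whether, in large genus, there is any polyhedral action with no fixed point.
We note that Theorem~\ref{thrm:main} is not a formal consequence of property~(T), which for mapping class groups is the subject of the recent preprint \cite{Yang}: there are Kazhdan groups that act geometrically on two-dimensional Euclidean buildings.
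Examples are given in Appendix~\ref{sec:examples}, and surfaces of genus less than three are discussed in Appendix~\ref{sec:exceptions}.

\section{Preliminaries}

Throughout, $S$ is a compact, connected, orientable surface of genus $g \geq 3$.
It carries a finite, possibly empty, set of marked points, which may lie on $\partial S$.
All CAT(0) spaces are complete and all actions are by isometries.

\subsection{Objects}

We fix notation for four standard objects.

\subsubsection{Mapping class groups}
As in \cite{BDT}, elements of $\EMod(S)$ may reverse orientation and may permute marked points and boundary components.
The $i$th \emph{point-pushing subgroup} of $G_{g,n}$ is the kernel of the map $G_{g,n} \to G_{g,n-1}$ that forgets the $i$th marked point.
It is finitely generated.

We use two elementary facts about CAT(0) spaces \cite[Section~2]{Bri12}.
Finitely many commuting elliptic isometries have a common fixed point.
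A group has a fixed point if a subgroup of finite index does.

\subsubsection{Moduli space}
\label{sec:moduli}
Let $\calT = \calT_{g,n}$ be Teichm\"uller space, which has complex dimension $N = 3g-3+n$.
Let $\calM = \calT/G_{g,n}$ be moduli space and let $\Mbar = \Mbar_{g,n}$ be its Deligne--Mumford compactification, with boundary $\Delta$.
We treat these as orbifolds and refer to \cite{ACG} for their basic properties.
Fix an orbifold K\"ahler form $\omega_0$ on $\Mbar$.

Every point of $\Mbar$ has a \emph{standard chart}.
This is a polydisc $\DD^N$, with coordinates $q_1, \ldots, q_r, z_{r+1}, \ldots, z_N$, in which $\Delta = \{q_1 \cdots q_r = 0\}$.
Each component of its preimage in $\calT$ is a universal cover of $\DD^N - \Delta$.
The deck group is generated by the Dehn twists about $r$ disjoint curves, and has finite index in the stabiliser of the component.

The space $H^2(\Mbar;\RR)$ is spanned by the Hodge class $\lambda$, the cotangent classes $\psi_i$, and the boundary classes $\delta_\irr$ and $\delta_{h,J}$ \cite{AC}.
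Here $\delta_{h,J}$ corresponds to a node that cuts off a curve of genus $h$ carrying the marked points in $J$.
The classes $\lambda$ and $\psi_i$ are nef.

\subsubsection{Polyhedral complexes}
A \emph{polyhedral complex} is an $M_\kappa$--polyhedral complex with $\kappa \leq 0$ and finitely many isometry types of cells \cite[Chapter~I.7]{BH}.
It is \emph{piecewise hyperbolic} if $\kappa = -1$.
After barycentric subdivision the complex is simplicial, and the fixed set of any group of cellular isometries is a subcomplex.

\begin{theorem}[{\cite{Bri99} \cite{Bri10}}]
\label{thrm:twists}
Cellular isometries of a CAT(0) polyhedral complex are semisimple.
In any action of $G_{g,n}$ by semisimple isometries on a CAT(0) space, every Dehn twist is elliptic. \qed
\end{theorem}

\begin{lemma}
\label{lem:ultralimit}
Let a finitely generated group $G$ act cellularly on a CAT(0) polyhedral complex $X$.
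Suppose that $p_j \in X$ are points such that $d(p_j, fp_j)$ is bounded for each $f \in G$.
Then any ultralimit $X_\infty$ of $(X,p_j)$ is a CAT(0) polyhedral complex, built from shapes that occur in the subdivision of $X$, and $G$ acts on it cellularly.
A finitely generated subgroup that has a fixed point in $X_\infty$ has one in $X$.
\end{lemma}

\begin{proof}
Assume that $X$ is simplicial and let $X^*$ be the ultrapower of the underlying abstract simplicial complex.
As there are only finitely many shapes, each simplex of $X^*$ inherits one.
A geodesic of length at most $\ell$ in $X$ is a concatenation of boundedly many segments, each in a simplex, with the bound depending only on $\ell$ and the shapes \cite[Theorem~I.7.28]{BH}.
Such concatenations pass to the ultrapower, and conversely every finite concatenation in $X^*$ comes from concatenations of the same length in $X$.
Hence $X_\infty$ is equivariantly isometric to a component of $X^*$.

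A subgroup that fixes a point of $X_\infty$ preserves a simplex of $X^*$.
This is represented by a sequence of simplices of $X$, and finitely many generators simultaneously preserve almost all of these.
So the subgroup has a bounded orbit in $X$.
\end{proof}

\subsubsection{Harmonic maps}
We use the theory of \cite{KS93}.
A locally Lipschitz map $u$ from a Riemannian manifold to a CAT(0) space has a \emph{pullback tensor} $\pi_u$.
This is a locally bounded, measurable field of positive semidefinite symmetric forms.
In coordinates, for each vector $b$ and almost every $x$,
\[ \pi_u(b,b)(x) = \lim_{\eps \to 0} \eps^{-2} d\big(u(x+\eps b), u(x)\big)^2. \]
The \emph{energy} $E(u) = \int \tr \pi_u$ extends to a convex, lower semicontinuous function on $L^2$ maps.
A map is \emph{harmonic} if it minimises energy on all small balls.
The Dirichlet problem has a unique solution.
Harmonic maps satisfy interior Lipschitz bounds in terms of their energy \cite[Theorem~2.4.6]{KS93}, and if $u$ and $v$ are harmonic then $d(u,v)^2$ is subharmonic.
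Varying a harmonic map by diffeomorphisms of the domain shows that, weakly,
\begin{equation}
\label{eq:stationary}
\operatorname{div} \pi_u = \tfrac{1}{2} d (\tr \pi_u).
\end{equation}

On a complex manifold we extend $\pi_u$ complex bilinearly and set
\[ \theta_u = i \sum \pi_{\alpha\bar\beta} \, dz_\alpha \wedge d\bar z_\beta \quad \textrm{and} \quad \varphi_u = \sum \pi_{\alpha\beta} \, dz_\alpha \, dz_\beta. \]
The form $\theta_u$ is non-negative, and $|\varphi_u(Z,W)|^2 \leq \pi_u(Z,\bar Z)\,\pi_u(W,\bar W)$.
If $\varphi_u = 0$ then the real rank of $\pi_u$ is twice the rank of the Hermitian form $\theta_u$.

\subsection{Stratified spaces}

We normalise the curvature tensor so that $\Rm(a,b,a,b)$ is the sectional curvature when $a$ and $b$ are orthonormal.
A Riemannian manifold has \emph{non-positive complex sectional curvature} if $\Rm(Z,W,\bar Z,\bar W) \leq 0$ for all complexified tangent vectors $Z$ and $W$.
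This holds whenever the curvature operator is non-positive.

\begin{definition}
\label{def:stratified}
A \emph{stratified space} is a CAT(0) space $X$ together with a family of subsets, its \emph{strata}, such that:
\begin{itemize}
\item each stratum is a smooth Riemannian manifold of non-positive complex sectional curvature, whose inclusion into $X$ locally preserves distances, and
\item each separable subset of $X$ is covered by countably many strata.
\end{itemize}
We write $\dim X$ for the supremum of the dimensions of the strata.
\end{definition}

Nothing is assumed about how the strata fit together.
A CAT(0) polyhedral complex is stratified by its open cells.
Indeed, every open cell that meets a separable set is a face of one that meets a given countable dense subset of it.

\begin{definition}
\label{def:tame}
An action of $G_{g,n}$ on a stratified space $X$ is \emph{tame} if either:
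\begin{enumerate}
\item $X$ is a polyhedral complex and the action is cellular, or
\item every Dehn twist is elliptic and, for a finite generating set $F$, the function $p \mapsto \max_{f \in F} d(p,fp)$ has bounded sublevel sets.
\end{enumerate}
\end{definition}

The condition on sublevel sets is the standard hypothesis for the existence of equivariant harmonic maps \cite[Section~2]{KS97}.

\section{The curvature of a harmonic map}

In this section $u$ is a harmonic map from a Riemannian manifold of dimension $m$, with metric $\gamma$, to a CAT(0) space $X$.
We write $\pi = \pi_u$.
Strata play no role until Section~\ref{sec:pluri}.

\subsection{Difference quotients}

We identify each point of $X$ with its Dirac mass.
For compactly supported signed measures of total mass zero, set
\[ \langle \mu, \nu \rangle = -\tfrac{1}{2} \iint d(p,q)^2 \, d\mu(p) \, d\nu(q) \quad \textrm{and} \quad Q(\mu) = \langle \mu, \mu \rangle. \]
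This is the bilinear extension of the quasi-inner product of Berg and Nikolaev \cite{BN}.
We have $Q(p-q) = d(p,q)^2$, but in general $Q$ is indefinite.
Reshetnyak's quadrilateral inequality \cite[Proposition~2.4]{Sturm} says that
\begin{equation}
\label{eq:CS}
|\langle p-q, p'-q' \rangle| \leq d(p,q) \, d(p',q').
\end{equation}
Expanding $D = Q(p-q-p'+q')$ in two ways, we obtain
\begin{equation}
\label{eq:defect}
\begin{gathered}
\big(d(p,q)-d(p',q')\big)^2 \leq D \leq \big(d(p,q)+d(p',q')\big)^2, \\
\big(d(p,p')-d(q,q')\big)^2 \leq D.
\end{gathered}
\end{equation}
If $p_t$ and $q_s$ are geodesics parametrised by $[0,1]$ then two applications of the CAT(0) inequality give
\begin{equation}
\label{eq:convex}
d(p_t,q_s)^2 \leq Q\big((1-t)p_0 + tp_1 - (1-s)q_0 - sq_1\big).
\end{equation}

Now work in a coordinate domain $\Omega \subseteq \RR^m$.
For a function $F$, whose values are numbers or measures, write
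\[ \nabla^\eps_b F(x) = \eps^{-1}\big(F(x+\eps b) - F(x)\big). \]
Positive definite matrices form the interior of the cone spanned by the matrices $b \otimes b$.
So, after shrinking $\Omega$, the energy takes the form
\[ E(v) = \sum_j \int c_j \, \pi_v(b_j,b_j) \, dx \]
for finitely many constant unit vectors $b_j$ and smooth positive functions $c_j$.
We may assume that the $b_j \otimes b_j$ span the symmetric matrices, that any given unit vector is among the $b_j$, and that each $c_j$ is an affine function of the matrix $\sqrt{\det\gamma}\,\gamma^{-1}$.

The next lemma refines the comparison argument of \cite[Section~2.4]{KS93} by retaining the gain in convexity.

\begin{lemma}[Comparison lemma]
\label{lem:comparison}
For $i = 0,1$, let $u_i \from \Omega \to X$ be an $L$--Lipschitz minimiser of the energy with coefficients $c^i_j$.
Suppose that $L^{-1} \leq c^i_j \leq L$ and $|c^1_j - c^0_j| \leq \delta$.
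Set
\[ w = d(u_0,u_1) \quad \textrm{and} \quad D_j^\eps = Q\big(\nabla^\eps_{b_j} u_1 - \nabla^\eps_{b_j} u_0\big). \]
Then, for all smooth compactly supported functions $\eta \geq 0$ and $\zeta$,
\begin{align}
\label{eq:subsolution}
\sum_j \int c^0_j \, \partial_{b_j}\eta \; \partial_{b_j}(w^2) &\leq C \int \big(\delta^2 \eta + \delta w |d\eta|\big), \\
\label{eq:caccioppoli}
\limsup_{\eps \to 0} \sum_j \int \zeta^2 D_j^\eps &\leq C \int \big(\delta^2 \zeta^2 + w^2 |d\zeta|^2\big), \\
\label{eq:tensors}
\int \zeta^2 |\pi_{u_1} - \pi_{u_0}|^2 &\leq C \int \big(\delta^2 \zeta^2 + w^2 |d\zeta|^2\big),
\end{align}
where $C$ depends only on $L$ and the $b_j$.
\end{lemma}

\begin{proof}
We drop the indices $j$ and $\eps$, and write $\bar F$ for the mean of $F(x)$ and $F(x+\eps b)$.
Let $W = u_1 - u_0$, so that $\nabla(\eta W) = \bar\eta \, \nabla W + (\nabla\eta) \bar W$.
By \eqref{eq:CS} and \eqref{eq:defect},
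\begin{gather*}
0 \leq Q(\nabla W) = D \leq 4L^2, \qquad \langle \nabla W, \bar W \rangle = \tfrac12 \nabla(w^2), \qquad |\langle \nabla u_1, \bar W \rangle| \leq L \bar w, \\
|\langle \nabla u_1, \nabla W \rangle| = \tfrac12 \big|Q(\nabla u_1) - Q(\nabla u_0) + D\big| \leq 2L\sqrt{D}.
\end{gather*}
In particular $Q(\nabla(\eta W))$ is bounded independently of $\eps$.

For small $t > 0$, move $u_0(x)$ and $u_1(x)$ towards each other, each by the fraction $t\eta(x)$ of the geodesic joining them.
This gives competitors $v_0$ and $v_1$.
By \eqref{eq:convex},
\[ Q(\nabla v_0) \leq Q\big(\nabla u_0 + t\nabla(\eta W)\big) \quad \textrm{and} \quad Q(\nabla v_1) \leq Q\big(\nabla u_1 - t\nabla(\eta W)\big). \]
Add the two inequalities expressing the minimality of the $u_i$, divide by $t$ and let $t \to 0$.
We obtain
\[ \limsup_{\eps \to 0} \sum \int \Big( c^0 \langle \nabla W, \nabla(\eta W) \rangle + (c^1 - c^0) \langle \nabla u_1, \nabla(\eta W) \rangle \Big) \leq 0. \]
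Inserting the estimates above, and using $2L\delta\sqrt{D} \leq \frac12 c^0 D + C\delta^2$, gives
\begin{equation}
\label{eq:master}
\limsup_{\eps \to 0} \sum \int c^0 \eta D + \sum \int c^0 \, \partial_b\eta \; \partial_b(w^2) \leq C \int \big(\delta^2 \eta + \delta w |d\eta|\big).
\end{equation}
This implies \eqref{eq:subsolution}.

Now take $\eta = \zeta^2$.
By \eqref{eq:defect} we have $|\partial_b w|^2 \leq \liminf D$ almost everywhere.
Also
\[ |\partial_b\eta \; \partial_b(w^2)| \leq \tfrac12 \zeta^2 |\partial_b w|^2 + 8w^2 |\partial_b \zeta|^2. \]
So Fatou's lemma lets us absorb the second term of \eqref{eq:master}, which proves \eqref{eq:caccioppoli}.
Finally, \eqref{eq:defect} shows that $|\pi_{u_1}(b,b) - \pi_{u_0}(b,b)|^2 \leq 4L^2 \liminf D$, and \eqref{eq:tensors} follows.
\end{proof}

For a vector $v$, define the \emph{chord defect}
\[ \Gamma_v(x) = \int_0^1 \pi(v,v)(x+sv) \, ds - d\big(u(x),u(x+v)\big)^2. \]
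It is non-negative almost everywhere, by the Cauchy--Schwarz inequality.

\begin{lemma}[Chord lemma]
\label{lem:chord}
The tensor $\pi$ lies in $W^{1,2}_\loc$.
For each vector $b$, the functions $h^{-4}\Gamma_{hb}$ remain bounded in $L^1_\loc$ as $h \to 0$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:comparison} to $u_0 = u$ and $u_1 = u(\,\cdot + a)$, for a small vector $a$.
Both $\delta$ and $w$ are $O(|a|)$, so \eqref{eq:tensors} gives the first claim.

For the second, we may assume that $b$ is one of the $b_j$.
Put $V_s = \nabla^\eps_b u(x+sb)$.
By bilinearity,
\[ h \int_0^h Q(V_s) \, ds - Q\left( \int_0^h V_s \, ds \right) = \frac12 \int_0^h \!\! \int_0^h Q(V_s - V_{s'}) \, ds \, ds'. \]
The measure $\int_0^h V_s \, ds$ is the mean of $u(x+sb)$ over $s \in [h,h+\eps]$ minus its mean over $s \in [0,\eps]$.
Hence the left-hand side tends to $\Gamma_{hb}(x)$ as $\eps \to 0$.
Multiply by $\zeta^2$ and integrate over $x$.
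The integrand on the right is at most $4L^2$, so we may pass $\limsup_{\eps \to 0}$ inside the integral over $s$ and $s'$.
By \eqref{eq:caccioppoli} with $a = (s-s')b$, the result is $O(h^4)$.
\end{proof}

\subsection{The curvature measure}

In coordinates, define the distribution
\[ R_{ijkl} = \partial_i\partial_k \pi_{jl} + \partial_j\partial_l \pi_{ik} - \partial_i\partial_l \pi_{jk} - \partial_j\partial_k \pi_{il}. \]
It has the algebraic symmetries of a curvature tensor, and it satisfies the Bianchi identity
\begin{equation}
\label{eq:bianchi}
\partial_h R_{ijkl} + \partial_i R_{jhkl} + \partial_j R_{hikl} = 0.
\end{equation}
For a smooth map $v$ to a Riemannian manifold, with $v_i = \partial_i v$ and $v_{ij} = \nabla_i v_j$, direct differentiation gives
\begin{equation}
\label{eq:gauss}
\tfrac12 R_{ijkl} = \langle v_{il}, v_{jk} \rangle - \langle v_{ik}, v_{jl} \rangle - \Rm(v_i,v_j,v_k,v_l).
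\end{equation}
Thus negative curvature of the target contributes positively to $R$.

\begin{lemma}
\label{lem:measure}
The distribution $R$ is a Radon measure.
\end{lemma}

\begin{proof}
Fix vectors $a$ and $b$, and consider the parallelogram with vertices $x \pm \frac{h}{2}a \pm \frac{h}{2}b$.
To the segment from $y$ to $y+v$ assign the number $\int_0^1 \pi(v,v)(y+sv) \, ds$.
Let $L_h(x)$ be the sum of these numbers over the four sides minus their sum over the two diagonals.
The same combination of the squared distances between the images of the vertices is non-negative, by \eqref{eq:defect}.
Hence $L_h$ is at least minus the sum of the chord defects of the diagonals.

If $\pi$ is smooth then Taylor expansion gives
\[ h^{-4} L_h \to \tfrac16 \big( \partial_a^2 \pi(b,b) + \partial_b^2 \pi(a,a) - 2\partial_a\partial_b \pi(a,b) \big) = \tfrac16 R(a,b,a,b). \]
Expanding the test function instead, the same limit holds in the sense of distributions in general.
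By Lemma~\ref{lem:chord}, $R(a,b,a,b)$ is bounded below by a measure, and so it is a measure.
These components determine $R$ by polarisation.
\end{proof}

Write the part of $R$ that is singular with respect to Lebesgue measure as $P\nu$, where $\nu$ is a positive measure and $|P| = 1$.
We control $P$ using the following result.

\begin{theorem}[{\cite[Theorem~1.1]{DPR}}]
\label{thrm:DPR}
Suppose that a vector-valued Radon measure $\mu$ satisfies $\sum A_i \partial_i \mu = 0$, where the $A_i$ are constant matrices.
Then, almost everywhere with respect to the singular part of $|\mu|$, the vector $d\mu/d|\mu|$ lies in the kernel of $\sum \xi_i A_i$ for some $\xi \neq 0$. \qed
\end{theorem}

\begin{proposition}
\label{prop:singular}
For $\nu$--almost every $x$, the tensor $P(x)$ is positive semidefinite as a quadratic form on $\Lambda^2 \RR^m$.
\end{proposition}

\begin{proof}
We first show that the contraction $(\Ric P)_{ik} = \gamma^{jl} P_{ijkl}$ is positive semidefinite.
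Let $\Delta_\gamma$ denote the connection Laplacian.
Since $\pi \in W^{1,2}_\loc$, differentiating \eqref{eq:stationary} shows that $\gamma^{jl} R_{ijkl}$ and $(\Delta_\gamma \pi)_{ik}$ differ by an $L^2_\loc$ function.
So $\Delta_\gamma \pi$ is a measure, with singular part $(\Ric P)\nu$.

Fix a point $x$.
Let $B_r$ be the coordinate ball about $x$, and let $\eta_r$ be a rescaled bump function that is supported in $B_r$ and equals one on $B_{r/2}$.
Now pass to normal coordinates at $x$ and let $a$ be a constant unit vector field in these coordinates.
The derivatives of the $c_j$ vanish at $x$.
So, for $h < r$, Lemma~\ref{lem:comparison} applies on $B_r$ to $u$ and $u(\,\cdot + ha)$ with $\delta = O(rh)$.
Dividing \eqref{eq:subsolution} by $h^2$, integrating by parts and letting $h \to 0$ gives
\[ \int \pi(a,a) \, \Delta_\gamma \eta_r \geq -Cr^m. \]
The difference between $\Delta_\gamma(\pi(a,a))$ and $(\Delta_\gamma\pi)(a,a)$ is bounded by $C(|\pi| + |\nabla\pi|)$.
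Hence there is a locally integrable function $F$, independent of $x$, such that
\[ \int \eta_r \, (\Ric P)(a,a) \, d\nu \geq -C\int_{B_r} F. \]
For $\nu$--almost every $x$, both $r^m$ and $\int_{B_r} F$ are $o(\nu(B_r))$, and $x$ is a Lebesgue point of $P$ with respect to $\nu$.
Since $r^m = o(\nu(B_r))$, there are radii $r \to 0$ for which $\nu(B_r) \leq 2^m \nu(B_{r/2})$.
Dividing by $\int \eta_r \, d\nu$ and taking the limit along these radii shows that $\Ric P(x) \geq 0$.

Now apply Theorem~\ref{thrm:DPR} to \eqref{eq:bianchi}.
For $\nu$--almost every $x$ there is a unit covector $\xi$ such that $\xi \wedge P(\,\cdot\,,\,\cdot\,,a,b) = 0$ for all $a$ and $b$.
So the image of $P$, viewed as a symmetric operator on two-forms, consists of forms divisible by $\xi$.
Diagonalising, we have
\[ P = \sum_s t_s \, (\xi \wedge \beta_s) \otimes (\xi \wedge \beta_s) \]
where $\xi, \beta_1, \ldots, \beta_{m-1}$ are $\gamma$--orthonormal.
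Then $t_s = (\Ric P)(\beta_s,\beta_s) \geq 0$.
\end{proof}

\subsection{Pluriharmonicity}
\label{sec:pluri}

From now on $X$ is a stratified space.
The strata are used to control the absolutely continuous part of $R$.
We write $O(r^\infty)$ for a quantity that is $O(r^l)$ for every $l$.

\begin{lemma}[Approximation lemma]
\label{lem:approximation}
For almost every $x$ there is a stratum $Y$ such that, for all small $r$, there is a smooth harmonic map $v_r \from B_{r/2}(x) \to Y$ with $|dv_r| \leq C$,
\[ \sup d(u,v_r) = O(r^\infty) \quad \textrm{and} \quad \int_{B_{r/4}(x)} |\pi - \pi_{v_r}|^2 = O(r^\infty). \]
\end{lemma}

\begin{proof}
A small closed ball $K$ in a stratum $Y$ is a compact convex subset of $X$.
The image of $u$ is covered by the interiors $K^\circ \subseteq Y$ of countably many such balls.
So almost every $x$ belongs to, and is a density point of, some $u^{-1}(K^\circ)$.
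Fix such an $x$ and $K$, and let $\rho = d(u,K)$.

On any small ball in the domain, let $v$ be the harmonic map to $X$ whose boundary values are the nearest-point projection of $u$ to $K$.
Projection does not increase energy, so $v$ takes values in $K$ and $E(v) \leq E(u)$.
The function $d(u,v)^2$ is subharmonic, is at least $\rho^2$, and equals $\rho^2$ on the boundary.
As the ball was arbitrary, $\rho^2$ is subharmonic.
By the mean value inequality,
\[ \sup_{B_{r/2}(x)} \rho^2 \leq C \, \frac{|B_r(x) \cap \{\rho > 0\}|}{|B_r(x)|} \, \sup_{B_r(x)} \rho^2. \]
The fraction tends to zero, so iterating gives $\sup_{B_r(x)} \rho = O(r^\infty)$.

Let $v_r$ be the map $v$ for the ball $B_r(x)$.
By the maximum principle, $d(u,v_r) = O(r^\infty)$.
Its energy is $O(r^m)$, so it is uniformly Lipschitz on $B_{r/2}(x)$.
For small $r$ it takes values in $K^\circ$, and so it is smooth.
The last estimate is \eqref{eq:tensors} with $\delta = 0$.
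\end{proof}

\begin{theorem}
\label{thrm:pluri}
Let $G$ act properly discontinuously by holomorphic isometries on a K\"ahler manifold $(M,\omega)$ of complex dimension $N \geq 2$.
Suppose that there is a smooth proper function $\tau \from M/G \to [0,\infty)$ such that $d\tau$ and $\ddbar\tau$ are bounded.
Let $u \from M \to X$ be an equivariant harmonic map to a stratified space, with finite energy on $M/G$.
Then:
\begin{enumerate}
\item the current $\theta_u$ is closed and $\varphi_u$ is holomorphic;
\item for every $p \in X$, the function $d(u,p)$ is plurisubharmonic and $\ddbar \, d(u,p)^2 \geq 2\theta_u$;
\item $\rank \pi_u \leq \dim X$ almost everywhere; and
\item if all strata have constant curvature $-1$ then $\theta_u \wedge \theta_u = 0$ almost everywhere.
\end{enumerate}
\end{theorem}

\begin{proof}
In holomorphic coordinates, the coefficients of $\ddbar\theta_u$ are the components of $R$ with two holomorphic indices followed by two antiholomorphic ones.
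Thus, in a unitary frame and for some constant $c > 0$,
\[ \sigma_u := \ddbar\theta_u \wedge \omega^{N-2} = c \sum_{\alpha,\beta} R(Z_\alpha, Z_\beta, \bar Z_\alpha, \bar Z_\beta) \, \omega^N. \]
By Lemma~\ref{lem:measure} and Proposition~\ref{prop:singular}, this is a measure with non-negative singular part.
For a smooth harmonic map $v$ to a stratum, \eqref{eq:gauss} gives the Siu--Sampson formula
\begin{equation}
\label{eq:siu}
\sigma_v = 2c \sum_{\alpha,\beta} \Big( |v_{\alpha\bar\beta}|^2 - \Rm(v_\alpha, v_\beta, v_{\bar\alpha}, v_{\bar\beta}) \Big) \, \omega^N,
\end{equation}
to which both terms contribute non-negatively.

Let $x$ and $v_r$ be as in Lemma~\ref{lem:approximation}.
Let $\eta_r \geq 0$ be a rescaled bump function on $B_{r/4}(x)$, now normalised to have integral one.
When a linear differential expression in $\pi_u$ is paired with $\eta_r$, replacing $u$ by $v_r$ changes the result by $O(r^\infty)$.
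Also, for almost every $x$, the pairing of a measure with $\eta_r$ tends to the density of its absolutely continuous part.
So \eqref{eq:siu} shows that the density of $\sigma_u$ is non-negative.
Hence $\sigma_u \geq 0$.

Let $\chi$ be a smooth decreasing function that equals one on $(-\infty,0]$ and zero on $[1,\infty)$, and put $\chi_j = \chi(\tau - j)$.
The forms $\ddbar\chi_j$ are uniformly bounded and are supported in $\{\tau \geq j\}$.
As the energy is finite,
\[ \int_{M/G} \chi_j \, \sigma_u = \int_{M/G} \ddbar\chi_j \wedge \theta_u \wedge \omega^{N-2} \to 0. \]
Therefore $\sigma_u = 0$.
It follows that, for almost every $x$ and with $v = v_r$,
\begin{equation}
\label{eq:small}
\int \eta_r \sum_{\alpha,\beta} \Big( |v_{\alpha\bar\beta}|^2 + \big|\Rm(v_\alpha, v_\beta, v_{\bar\alpha}, v_{\bar\beta})\big| \Big) \to 0 \quad \textrm{as} \; r \to 0.
\end{equation}
We now check the four claims in turn.

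(1) Both $d\theta_v$ and $\bar\partial\varphi_v$ are bounded by $C\sum |v_{\alpha\bar\beta}|$.
So, by \eqref{eq:small}, the pairings of $d\theta_u$ and $\bar\partial\varphi_u$ with $\eta_r$ tend to zero.
These distributions are $L^2_\loc$ functions by Lemma~\ref{lem:chord}, and hence they vanish.

(2) Let $f = d(\,\cdot\,,p)$ and $t = 0$, or let $f = d(\,\cdot\,,p)^2$ and $t = 2$.
In both cases $f$ is locally Lipschitz and $f'' \geq t$ along unit speed geodesics.
For a constant vector $Z$ of type $(1,0)$, we must show that
\[ \mu = \partial_Z \partial_{\bar Z} (f \circ u) - t \, \pi(Z,\bar Z) \]
is non-negative.
By the CAT(0) inequality, the squared distance from $u(y)$ to the midpoint of $u(y \pm hb)$ is at most $\frac14 \Gamma_{2hb}(y-hb)$.
So, by convexity,
\[ f(u(y+hb)) + f(u(y-hb)) - 2f(u(y)) \geq -C \, \Gamma_{2hb}(y-hb)^{1/2}. \]
By Lemma~\ref{lem:chord}, $\partial_b^2(f \circ u)$ is bounded below by an $L^2_\loc$ function.
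Thus $\mu$ is a measure with non-negative singular part.

For the smooth map $v = v_r$, choose a subgradient $\xi$ of $f|_Y$ at $v(y)$, so that $f(\exp V) \geq f(v(y)) + \xi(V) + \frac{t}{2}|V|^2$ for small $V$.
Summing second differences along the real and imaginary parts of $Z$ shows that, as distributions,
\[ \partial_Z \partial_{\bar Z} (f \circ v) \geq t \, \pi_v(Z,\bar Z) - C\sum |v_{\alpha\bar\beta}|. \]
Since $f \circ u - f \circ v_r = O(r^\infty)$, it follows from \eqref{eq:small} that the density of $\mu$ is also non-negative.

(3) If $x$ is a Lebesgue point of $\pi$ then $\int \eta_r |\pi_{v_r} - \pi(x)| \to 0$.
So $\pi(x)$ is a limit of forms of rank at most $\dim Y$.

(4) In curvature $-1$ the second term of \eqref{eq:small} is $\sum |v_\alpha \wedge v_\beta|^2$.
This is a positive multiple of $\theta_v^2 \wedge \omega^{N-2} / \omega^N$.
Passing to the limit as in (3) gives $\theta_u(x)^2 = 0$.
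\end{proof}

\section{The intersection theory of \texorpdfstring{$\Mbar_{g,n}$}{moduli space}}

We need two algebraic facts, one for $\varphi_u$ and one for $\theta_u$.

\subsection{Symmetric differentials}

Let $\Omega_{g,n} = \Omega^1(\log \Delta)$ be the logarithmic cotangent bundle of $\Mbar_{g,n}$.

\begin{definition}
A holomorphic section $\varphi$ of $\Sym^2 \Omega_{g,n}$ is \emph{residue-free} if, in every standard chart and for every $j$, its contraction with $q_j \partial/\partial q_j$ vanishes along $\{q_j = 0\}$ as a section of $\Omega_{g,n}$.
\end{definition}

For the sake of the induction, the next statement allows any $g \geq 0$.

\begin{proposition}
\label{prop:no_differentials}
If $2g-2+n > 0$ then every residue-free section of $\Sym^2 \Omega_{g,n}$ is zero.
\end{proposition}

\begin{proof}
We induct on $3g-3+n$.
There is nothing to prove when this is zero, so assume that $g \geq 1$ or $n \geq 4$.
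Suppose that $\varphi \neq 0$ is residue-free.
Abbreviate $\delta_{0,\{i,j\}}$ to $\delta_{ij}$.

The divisors $\delta_\irr$ and $\delta_{ij}$ are the images of gluing maps $\iota \from \Mbar_{g',n'} \to \Mbar_{g,n}$, where $(g',n')$ is $(g-1,n+2)$ and $(g,n-1)$ respectively.
The kernel of the residue map on $\iota^*\Omega_{g,n}$ is $\Omega_{g',n'}$.
So the restriction of $\varphi$ along $\iota$ is a section of $\Sym^2 \Omega_{g',n'}$, and it is again residue-free.
By induction, $\varphi$ vanishes along $\delta_\irr$ and along every $\delta_{ij}$.

The fibre of $\Omega_{g,n}$ at a stable curve $(C,p_1,\ldots,p_n)$ is the space of sections of $\omega_C^{\otimes 2}(\sum p_i)$.
On the universal curve $\Mbar_{g,n+1}$, with additional marked point $x$, this line bundle has class $2\psi_x - \sum_i \delta_{ix}$.
Evaluating $\varphi$ at two additional points $x$ and $y$ therefore gives a non-zero section of a line bundle on $\Mbar_{g,n+2}$ with class
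\[ 2(\psi_x - \delta_{xy}) + 2(\psi_y - \delta_{xy}) - \sum_i \big( \delta_{ix} + \delta_{iy} + 2\delta_{0,\{i,x,y\}} \big). \]
This section vanishes along $\delta_\irr$ and along $\delta_{ij}$ for $1 \leq i < j \leq n$.
Adding effective boundary classes, we find that
\[ B = 2\psi_x + 2\psi_y - \sum_i \delta_{iy} - \sum_{i<j} \delta_{ij} - \delta_\irr \]
is effective.
Since $\psi_x$ is nef, $B \cdot \psi_x^{e} \geq 0$, where $e = 3g-2+n$.

We now compute this number.
Let $w_g = 1/(24^g g!)$.
By the Witten--Kontsevich theorem \cite{Kon} and the string equation, the top power of $\psi_1$ on $\Mbar_{g,l}$ is $w_g$ for every $l \geq 1$ in the stable range.
Together with the dilaton equation, this gives
\begin{gather*}
\psi_x \cdot \psi_x^e = \delta_{iy} \cdot \psi_x^e = \delta_{ij} \cdot \psi_x^e = w_g, \qquad \psi_y \cdot \psi_x^e = (2g-1+n) \, w_g, \\
\delta_\irr \cdot \psi_x^e = \tfrac12 w_{g-1} = 12g \, w_g,
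\end{gather*}
where $w_{-1} = 0$.
Hence
\[ \frac{B \cdot \psi_x^e}{w_g} = 2 + 2(2g-1+n) - n - \binom{n}{2} - 12g = -8g - \frac{n(n-3)}{2}. \]
This is negative when $g \geq 1$ or $n \geq 4$, which is a contradiction.
\end{proof}

\subsection{Nef classes}

We return to $g \geq 3$.
Let $F_i$ be a general fibre of the map $\Mbar_{g,n} \to \Mbar_{g,n-1}$ that forgets the $i$th point.
For rational classes, the following is a consequence of \cite[Theorem~0.9]{GKM}.
We need it for real classes, so we derive it from the inequalities of that paper.

\begin{proposition}
\label{prop:nef}
Let $\theta \in H^2(\Mbar_{g,n};\RR)$ be nef and non-zero.
Let $I = \{ i : \theta \cdot F_i > 0 \}$ and $e = 3g-3+|I|$.
Then $\theta^e \cdot [\omega_0]^{N-e} > 0$.
\end{proposition}

\begin{proof}
Write $\alpha \succeq \beta$ if $\alpha - \beta$ is pseudo-effective.
Express $\theta$ as
\[ \theta = a\lambda + \sum_i c_i \psi_i - b \, \delta_\irr - \sum b_{h,J} \, \delta_{h,J} \]
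and put $b_{0,\{i\}} = c_i$.
By \cite[Theorem~2.1]{GKM}, intersecting with the one-dimensional boundary strata gives
\begin{gather*}
a - 12b + b_{1,\emptyset} \geq 0, \qquad 0 \leq b_{h,J} \leq 2b \quad \textrm{for} \; 1 \leq h \leq g-1, \\
b_{0,J} \geq 0, \qquad b_{0,J \sqcup J'} \leq b_{0,J} + b_{0,J'}.
\end{gather*}
In particular $a \geq 10b \geq 0$.
By a theorem of Moriwaki \cite[Theorem~B]{Moriwaki}, the class
\[ (8g+4)\lambda - g \, \delta_\irr - \sum_{1 \leq h \leq g/2} 4h(g-h) \, \delta_h \]
is pseudo-effective on $\Mbar_g$.
Note that $4h(g-h) \geq 2g$.
Let $K_i = \psi_i - \sum_{J \ni i} \delta_{0,J}$ be the pullback of $\psi_i$ from $\Mbar_{g,\{i\}}$, which is nef.
Subtracting $b/g$ times Moriwaki's class from $\theta$, we obtain
\begin{equation}
\label{eq:decomposition}
\theta \succeq a'\lambda + \sum_i c_i K_i + \sum_{|J| \geq 2} t_J \, \delta_{0,J},
\end{equation}
where $a' = a - (8+4/g)b$ and $t_J = \sum_{i \in J} c_i - b_{0,J}$.
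All of these coefficients are non-negative.
Moreover $t_J$ increases with $J$, and $t_{\{i,j\}} \leq c_i + c_j$.
Since $8 + 4/g < 10$, we have $a' > 0$ unless $a = 0$.
Finally,
\[ \theta \cdot F_i = (2g-2) \, c_i + \sum_{j \neq i} t_{\{i,j\}}. \]

We claim that $\theta \succeq \eps H$ for some $\eps > 0$, where $H$ is the pullback of a nef and big class on $\Mbar_{g,I}$.
There are two cases:
\begin{itemize}
\item Suppose that $I = \emptyset$.
Then every $c_i$ vanishes, and so does every $b_{0,J}$.
If $a$ were zero then $b$ and the remaining $b_{h,J}$ would vanish too, and so $\theta$ would be zero.
Hence $a' > 0$ and we take $H = \lambda$.
\item Otherwise take $H = \sum_{i \in I} K_i$.
This is big on $\Mbar_{g,I}$ because its top power is at least $(2g-2)^{|I|-1} w_g$.
It suffices to show that $\theta \succeq \eps K_i$ for each $i \in I$.
This is clear from \eqref{eq:decomposition} if $c_i > 0$.
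If $c_i = 0$ then there is a $j$ such that $t = t_{\{i,j\}}$ satisfies $0 < t \leq c_j$.
So
\[ \theta \succeq t \Big( K_j + \sum_{J \supseteq \{i,j\}} \delta_{0,J} \Big). \]
The class in brackets is the pullback of $\psi_j$ from $\Mbar_{g,\{i,j\}}$.
There $\psi_j$ is nef with top power $w_g$, hence big, and so it dominates a positive multiple of $K_i$.
\end{itemize}
Now $\theta^e - (\eps H)^e$ is the product of $\theta - \eps H$ with a sum of products of nef classes.
Therefore $\theta^e \cdot [\omega_0]^{N-e} \geq \eps^e H^e \cdot [\omega_0]^{N-e} > 0$.
\end{proof}

\section{Actions without fixed points}

In this section $G = G_{g,n}$.
We begin by choosing a metric on $\calM$ to which Theorem~\ref{thrm:pluri} applies.

Let $s$ be the defining section of $\mathcal{O}(\Delta)$.
Choose a smooth Hermitian metric on this line bundle such that $\ell = -\log |s|^2 > 1$, and put $\tau = \log \ell$.
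This function is proper on $\calM$.
For a constant $A$, let
\[ \omega = A\omega_0 - \ddbar\tau = A\omega_0 - \ell^{-1} \ddbar\ell + i\partial\tau \wedge \bar\partial\tau. \]
The form $\ddbar\ell$ extends smoothly to $\Mbar$.
So, when $A$ is large, $\omega \geq \omega_0 + i\partial\tau \wedge \bar\partial\tau$.
Thus $\omega$ is a K\"ahler form with respect to which $d\tau$ and $\ddbar\tau$ are bounded.
Near each point of $\Delta$ it is dominated by a product of Poincar\'e metrics on discs and punctured discs, so it has finite volume.
We give $\calT$ the lift of this metric.

\begin{proposition}[Existence]
\label{prop:existence}
Suppose that $G$ acts tamely, with no fixed point, on $X$.
After replacing $X$ by an ultralimit as in Lemma~\ref{lem:ultralimit} in the polyhedral case, there is a non-constant equivariant harmonic map $u \from \calT \to X$ with finite energy on $\calM$.
\end{proposition}

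\begin{proof}
We first build one equivariant map of finite energy.
Take a finite cover of $\Mbar$ by standard charts $U_a$ and a smooth subordinate partition of unity $\chi_a$.
Dehn twists are elliptic, by hypothesis or by Theorem~\ref{thrm:twists}.
So, by Section~\ref{sec:moduli}, we can equivariantly assign a point $p_V \in X$ to each component $V$ of the preimage of each $U_a$.
Let $u_0(x)$ be the barycentre of the points $p_V$ for which $x \in V$, with weights $\chi_a(x)$.
By compactness of $\Mbar$, only finitely many orbits of pairs $(V,V')$ ever have positive weights at the same point.
Barycentres depend on the weights in a Lipschitz manner \cite[Theorem~6.3]{Sturm}.
Hence $u_0$ is Lipschitz with respect to $\omega_0$, and so with respect to $\omega$.
Therefore $E(u_0) < \infty$.

In the second case of Definition~\ref{def:tame} we minimise directly, as in \cite[Section~2]{KS97}.
Let $\mathcal{E}$ be the set of equivariant maps of energy at most $E(u_0)$.
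Choose a connected, relatively compact, smooth domain in $\calT$ that contains a ball and its translates by the generators.
By the Poincar\'e inequality, each map in $\mathcal{E}$ is within bounded $L^2$ distance on this domain of a point $p$.
The generators move $p$ a bounded distance, so $p$ lies in a fixed bounded set.
Hence $\mathcal{E}$ is bounded in $L^2$ on compact sets, and so it is bounded in $L^2$ for some positive weight on $\calM$.
It is thus a bounded, closed, convex subset of a CAT(0) space of maps.
The convex, lower semicontinuous function $E$ attains its minimum there.

In the polyhedral case, exhaust $\calM$ by smooth sublevel sets $\calM_j$ of $\tau$.
Let $u_j$ minimise energy among the equivariant maps that agree with $u_0$ outside of $\calM_j$.
This exists by the same argument, now applying the Poincar\'e inequality to the distance from $u_0$.
Since $E(u_j) \leq E(u_0)$, on each compact set the maps $u_j$ are eventually harmonic and uniformly Lipschitz.
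So, for any $x_0 \in \calT$, the points $u_j(x_0)$ satisfy the hypothesis of Lemma~\ref{lem:ultralimit}.
The $u_j$ then have an equivariant ultralimit $u \from \calT \to X_\infty$.
By \cite[Theorem~3.11]{KS97}, such a limit of uniformly Lipschitz minimisers is harmonic as a map to the closed convex hull of its image, and its energy is at most $E(u_0)$.
Projecting to this hull shows that it is harmonic as a map to $X_\infty$.

In both cases $u$ is non-constant, as $G$ has no fixed point in the target.
\end{proof}

By Theorem~\ref{thrm:twists}, Dehn twists are still elliptic after passing to $X_\infty$.
We use this to control $u$ near $\Delta$.

\begin{proposition}[Extension]
\label{prop:extension}
Let $u$ be as in Proposition~\ref{prop:existence}.
Then $\varphi_u = 0$, and the extension of $\theta_u$ by zero is a closed positive current on $\Mbar$ with bounded local potentials.
\end{proposition}

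\begin{proof}
Work in a standard chart, which we shrink when necessary.
Let $p \in X$ be fixed by the Dehn twists associated to one component of its preimage.
Then $\rho = d(u,p)$ descends to $\DD^N - \Delta$, where it is continuous and, by Theorem~\ref{thrm:pluri}, plurisubharmonic.

We claim that $\rho$ is bounded.
Since $\omega \geq \omega_0$,
\begin{equation}
\label{eq:mass}
\int_{\calM} \theta_u \wedge \omega_0^{N-1} \leq \int_{\calM} \theta_u \wedge \omega^{N-1} < \infty.
\end{equation}
As $d\rho \otimes d\rho \leq \pi_u$, the function $\rho$ has finite Dirichlet integral on almost every punctured disc $\{0 < |q_j| \leq \frac12\}$ obtained by fixing the other coordinates.
On such a disc, let $\rho_0$ be the maximum of $\rho$ on the boundary circle.
The mean of $\max(\rho - \rho_0, 0)$ over the circle $|q_j| = \frac12 e^{-t}$ is a non-negative convex function of $t$ that vanishes at $t = 0$.
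It is $O(\sqrt{t})$ because the Dirichlet integral is finite, and so it is zero.
Thus $\rho \leq \rho_0$.
By continuity this holds on every such disc.
Applying it to each $q_j$ in turn proves the claim.

So $f = \rho^2$ extends to a bounded plurisubharmonic function on the chart.
Let $T$ be the extension of $\theta_u$ by zero.
By \eqref{eq:mass} and the Skoda--El Mir theorem \cite[Theorem~III.2.3]{Demailly}, $T$ is closed.
Write $T = \ddbar h$ with $h$ plurisubharmonic.
By Theorem~\ref{thrm:pluri} we have $\ddbar(f - 2h) \geq 0$.
So both $h$ and $f - 2h$ are locally bounded above, and hence $h$ is locally bounded.

For $\varphi_u$, use the coordinates $\log q_j$ and $z_l$ on the universal cover of $\DD^N - \Delta$.
About a given point, take the polydisc whose radius is $\frac12 \big|\log |q_j|\big|$ in the coordinate $\log q_j$ and is a fixed small constant in each $z_l$.
Rescale it to the unit polydisc.
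Pairing the inequality $2\theta_u \leq \ddbar f$ with a fixed test form bounds the mass of $\theta_u$ near the centre by $C \sup f$.
The coefficients of $\varphi_u$ are holomorphic and are dominated by those of $\theta_u$, so they are uniformly bounded at the centre.
In other words, $\varphi_u$ has bounded coefficients in the frame
\[ \big|\log |q_j|\big| \, q_j \frac{\partial}{\partial q_j}, \quad \frac{\partial}{\partial z_l}. \]
Hence $\varphi_u$ extends to a residue-free section of $\Sym^2 \Omega_{g,n}$.
By Proposition~\ref{prop:no_differentials} it is zero.
\end{proof}

\begin{proposition}[Rank]
\label{prop:rank}
Let $u$ be as in Proposition~\ref{prop:existence}.
There is a subset $I \subseteq \{1,\ldots,n\}$ such that:
\begin{itemize}
\item the form $\theta_u$ has rank at least $3g-3+|I|$ on a set of positive measure, and
\item for each $i \notin I$, the $i$th point-pushing subgroup fixes $u(\calT)$ pointwise.
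\end{itemize}
\end{proposition}

\begin{proof}
Let $T$ be the current of Proposition~\ref{prop:extension} and let $\theta \in H^2(\Mbar;\RR)$ be its class.
Since the local potentials of $T$ are bounded, they restrict to subharmonic functions on the normalisation of any curve in $\Mbar$.
So $\theta$ is nef.
It is non-zero because $u$ is non-constant.
Let $I$ and $e$ be as in Proposition~\ref{prop:nef}.

By Bedford--Taylor \cite{BT}, the power $T^e$ is a closed positive current that represents $\theta^e$ and puts no mass on $\Delta$.
On $\calM$ the coefficients of $T$ are locally bounded, and mollifying shows that there $T^e$ is the pointwise power $\theta_u^e$.
Thus
\[ \int_{\calM} \theta_u^e \wedge \omega_0^{N-e} = \theta^e \cdot [\omega_0]^{N-e} > 0. \]
This proves the first claim.

Suppose that $i \notin I$.
As $\theta \cdot F_i = 0$, the product of $T$ with the pullback of a volume form on $\Mbar_{g,n-1}$ has zero mass.
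So, almost everywhere, $\pi_u$ vanishes on the tangent spaces to the fibres of $\calT_{g,n} \to \calT_{g,n-1}$.
These fibres are connected, so by Fubini's theorem and continuity $u$ is constant on each of them.
The $i$th point-pushing subgroup preserves each fibre, which proves the second claim.
\end{proof}

We can now prove the results stated in the introduction.

\begin{theorem}
\label{thrm:sharp}
Suppose that $G_{g,n}$ acts tamely, with no fixed point, on a stratified space $X$.
If $k$ of the $n$ point-pushing subgroups have no fixed point then
\[ \dim X \geq 6g-6+2k. \]
For every $0 \leq k \leq n$ there is such an action for which equality holds.
\end{theorem}

\begin{proof}
Take $u$ as in Proposition~\ref{prop:existence}.
By Lemma~\ref{lem:ultralimit}, passing to $X_\infty$ neither raises the dimension nor creates a fixed point for a point-pushing subgroup.
So the set $I$ of Proposition~\ref{prop:rank} has at least $k$ elements.
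Since $\varphi_u = 0$, on a set of positive measure
\[ \rank \pi_u = 2 \rank \theta_u \geq 6g-6+2k. \]
The bound now follows from part~(3) of Theorem~\ref{thrm:pluri}.
Actions that attain it are described in Appendix~\ref{sec:examples}.
\end{proof}

\begin{theorem}
\label{thrm:main}
Let $S$ have genus $g \geq 3$.
Every cellular action of $\EMod(S)$ on a CAT(0) polyhedral complex of dimension less than $6g-6$ has a fixed point.
\end{theorem}

\begin{proof}
Let $\widehat{G}$ be the group of orientation-preserving mapping classes that fix $\partial S$ and the marked points pointwise.
Its image in $\EMod(S)$ has finite index, so it suffices to find a point fixed by $\widehat{G}$.
The boundary twists generate a central subgroup $Z$.
The quotient $\widehat{G}/Z$ is $G_{g,n}$, where $n$ counts the interior marked points and the boundary components.

Since $g \geq 3$, the group $\widehat{G}$ is perfect \cite[Section~5.1]{FM}.
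A hyperbolic isometry has infinite order in the abelianisation of its centraliser \cite[Proposition~2.1]{Bri12}.
So, by semisimplicity, the boundary twists are elliptic.
The fixed set of $Z$ is therefore a non-empty convex subcomplex of the barycentric subdivision.
The group $G_{g,n}$ acts cellularly on it, and has a fixed point by Theorem~\ref{thrm:sharp}.
\end{proof}

\begin{theorem}
\label{thrm:hyperbolic}
Let $S$ have genus $g \geq 3$.
Every cellular action of $\EMod(S)$ on a piecewise hyperbolic CAT(0) complex has a fixed point.
\end{theorem}

\begin{proof}
As in the previous proof, it suffices to consider $G_{g,n}$.
Suppose that there is no fixed point and take $u$ as in Proposition~\ref{prop:existence}.
Its target is piecewise hyperbolic, by Lemma~\ref{lem:ultralimit}.
So, by part~(4) of Theorem~\ref{thrm:pluri}, $\theta_u$ has rank at most one almost everywhere.
This contradicts Proposition~\ref{prop:rank}.
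\end{proof}

Both proofs use only the action of $\widehat{G}$.
So these two theorems also hold for the orientation-preserving and the pure mapping class groups.

\appendix

\section{Examples}
\label{sec:examples}

\subsection*{The Weil--Petersson completion}
Let $\overline{\calT}_{g,k}$ be the completion of $\calT_{g,k}$ in the Weil--Petersson metric.
It is a CAT(0) space and is the union of countably many convex strata, each of which is a product of Teichm\"uller spaces \cite{Wolpert}.
The Weil--Petersson metric has non-positive complex sectional curvature \cite{Schumacher} \cite{Wu}.
This is a consequence of the Tromba--Wolpert curvature formula, which takes the same form when there are marked points.
So $\overline{\calT}_{g,k}$ is a stratified space of dimension $6g-6+2k$.

Dehn twists act on it elliptically and pseudo-Anosov classes act hyperbolically.
The displacement function of a finite generating set has bounded sublevel sets, because the axes of independent pseudo-Anosov classes diverge \cite{DW}.
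Now let $G_{g,n}$ act through the map $G_{g,n} \to G_{g,k}$ that forgets $n-k$ points.
This action is tame and has no fixed point.
The point-pushing subgroups of the forgotten points act trivially.
The images of the other $k$ contain pseudo-Anosov classes.
Hence this action attains the bound of Theorem~\ref{thrm:sharp}.

\subsection*{The polygonalisation complex}
Suppose that $S$ is closed and has $n \geq 1$ marked points.
Then $\pol(S)$ is contractible and $\EMod(S)$ acts on it geometrically \cite{BDT}.
A triangulation has $6g-6+3n$ arcs and a minimal polygonalisation has $2g-1+n$ arcs, so $\pol(S)$ has dimension $4g-5+2n$.
This is less than $6g-6$ when $n < g$.
Thus ``CAT(0)'' cannot be weakened to ``contractible'' in Theorem~\ref{thrm:main}, even for cube complexes whose hyperplanes are all embedded and separating.

\section{Exceptional surfaces}
\label{sec:exceptions}

The groups $G_{0,4}$ and $G_{1,1}$ are infinite and virtually free.
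So, by forgetting points, every infinite $G_{g,n}$ with $g \leq 1$ acts on a tree with no fixed point.
In particular, Theorem~\ref{thrm:hyperbolic} fails for these groups.

In genus two, Dehn twists need not be elliptic.
Indeed, $G_{2,0}$ acts properly by semisimple isometries on a CAT(0) space of dimension $18$ \cite{Bri10}.
The construction in Proposition~\ref{prop:existence} does not apply to such actions, and we make no claim in this genus.

\end{document}
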